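\documentclass[11pt]{article}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\br}{\underline{\mathrm{R}}}

\title{On explicit tensors of border rank $3n-o(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Landsberg and Micha{\l}ek found in 2019 explicit complex $n\times n\times n$ tensors of border rank at least $2.02n$.
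We raise this bound to $3n-19n^{2/3}$.
Our tensors generate sum-rank metric codes whose blocks are defined by a strong subspace design, and the bound is deduced from the design property alone.
We also obtain border rank at least $3n-O((n\log n)^{2/3})$ over every field, with entries in the prime field, and with entries in $\{0,1\}$ in characteristic zero.
The coefficient $3$ matches the best one known for the rank of explicit complex tensors.
\end{abstract}

\begin{footnotesize}
\textbf{Keywords}: Border rank; explicit tensor; subspace design; sum-rank metric code; Koszul flattening; border substitution\\

\textbf{MSC2020}: Primary 68Q17; 15A69. Secondary 14N07; 94B05.
\end{footnotesize}

\section{Introduction}

Strassen in \cite{Strassen} showed how commutators of matrices give lower bounds on the \emph{border rank} of a tensor, that is, on the number of multiplications needed to approximate a bilinear map. Since then, finding tensors which provably have large border rank has been a basic problem of algebraic complexity theory.

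We regard a $k\times n\times n$ \textbf{tensor} over a field $\F$ as a linear map $T\colon \F^k\to\F^{n\times n}$. Its entries are the entries of the images of the standard basis vectors.

\begin{definition}(see \cite{BCS})\label{def:border}
The \textbf{rank} of $T$ is the least $R$ such that $T(x)=\sum_{j=1}^R \ell_j(x)Y_j$, where the $\ell_j$'s are linear forms and the $Y_j$'s are matrices of rank at most one.
The \textbf{border rank} $\br(T)$ is the least $R$ such that $T$ lies in the Zariski closure of the set of tensors of rank at most $R$ over the algebraic closure of $\F$.
\end{definition}

A generic $n\times n\times n$ tensor has border rank at least $n^2/3$, by a count of parameters. Much less is known for \textbf{explicit} tensors, that is, for sequences of tensors whose entries can be written down by a deterministic algorithm in time polynomial in $n$.

For the rank, Alexeev, Forbes and Tsimerman \cite{AFT} reached $3n-O(\log n)$ over every field. For the border rank, Landsberg \cite{Landsberg} reached $2n-O(1)$ over $\mathbb{C}$ by means of the \emph{Koszul flattenings} of Landsberg and Ottaviani \cite{LO}, and Derksen and Makam \cite{DM1,DM2} obtained such a bound in arbitrary characteristic.
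Koszul flattenings alone cannot go beyond $2n$. Landsberg and Micha{\l}ek \cite{LMhay} combined them with the \emph{border substitution method} of \cite{BL,LMmat} and obtained $2.02n$ over $\mathbb{C}$, for large $n$. To our knowledge, this is the best bound so far.
More recently, Dvir \cite{Dvir} used dimension expanders to construct $D\times n\times n$ tensors of rank at least $(2-\varepsilon)n$, with $D$ depending only on $\varepsilon$. His bound also holds for the border rank over $\mathbb{R}$ and $\mathbb{C}$.

This leaves the following two problems.

\begin{problem}\label{prob:A}
Construct explicit $n\times n\times n$ tensors of border rank at least $3n-o(n)$, as is possible for the rank.
\end{problem}

\begin{problem}\label{prob:B}
Do the same over small finite fields, and in characteristic zero with entries in $\{0,1\}$.
\end{problem}

We solve both of them.

\begin{theorem}\label{th:main}
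There is an absolute constant $C$ such that the following hold for every $n\geq 2$.
\begin{enumerate}
\item There is an explicit $n\times n\times n$ tensor with integer entries whose border rank is at least $3n-19n^{2/3}$ over every field of characteristic zero.
\item For every fixed prime $p$, there is an explicit $n\times n\times n$ tensor over $\F_p$ whose border rank is at least $3n-C(n\log n)^{2/3}$ over every field of characteristic $p$.
\item There is an explicit $n\times n\times n$ tensor with entries in $\{0,1\}$ whose border rank is at least $3n-C(n\log n)^{2/3}$ over every field of characteristic zero or two.
\end{enumerate}
\end{theorem}

We use \emph{subspace designs}, the subject of the work of Santonastaso and Zullo \cite{SZ}, which builds on \cite{NSZ}. There, a code made of several blocks is replaced by a list of subspaces $U_1,\ldots,U_t$, one for each block, and the weights of the code are read from the sums $\sum_i\dim(U_i\cap W)$, where $W$ is a hyperplane.
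We consider similar sums for a space of block diagonal matrices, and we let $W$ have small codimension.

The reason why this helps is as follows. Border substitution gains almost $n$, at the price of restricting the tensor to a small subspace which we cannot choose. In \cite{LMhay} this subspace is controlled through a symmetry of the tensor.
If the blocks come from a subspace design, then \emph{every} subspace of the relevant dimension projects onto almost all of a typical block. We show that each such block contributes almost twice its size to a Koszul flattening, and that these contributions add up. This gains almost $2n$ more.

\subsection{Organization of the paper}

Section \ref{sec:prel} collects the background on subspace designs, Koszul flattenings and algebraic groups.
In Section \ref{sec:first} we introduce the Koszul weight of a space of matrices and relate it to the border rank.
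In Section \ref{sec:bound} we bound the Koszul weight of spaces of small codimension, and we deduce a lower bound for the tensor of any strong subspace design.
Section \ref{sec:constr} contains the constructions which prove Theorem \ref{th:main}.
Some questions are collected in Section \ref{sec:concl}.

\section{Preliminaries}\label{sec:prel}

Throughout, $\K$ is an algebraically closed field of any characteristic. A tensor defined over a subfield of $\K$ is extended to $\K^k$ by linearity. We also use the following notation.

\begin{itemize}
\item $[n]$ is the set of the integers from $1$ to $n$;
\item $S^\perp$ is the orthogonal complement of $S\subseteq\K^k$ with respect to the standard bilinear form $x\cdot y$;
\item $\Gr(r,V)$ is the Grassmannian of the $r$-dimensional subspaces of $V$;
\item $E_{a,b}$ is the matrix with entry $1$ in position $(a,b)$ and $0$ elsewhere;
\item $\rk$ is the rank of a matrix or of a linear map.
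\end{itemize}

\subsection{Subspace designs}

The following notion is due to Guruswami and Xing.

\begin{definition}(see \cite{GX} and \cite[Definition 1.1]{SZ})
A list $\U=(U_1,\ldots,U_t)$ of subspaces of $\K^k$ is a \textbf{strong $(s,A)$-subspace design} if
\[ \sum_{i=1}^t\dim(U_i\cap W)\leq A \]
for all $W\in\Gr(s,\K^k)$.
\end{definition}

It is essential for us that $W$ ranges over the subspaces defined over an algebraically closed field. For this reason we do not use the designs obtained in \cite{SZ} from linearized polynomials, whose defining property concerns subspaces over a finite field. We use instead the folded Wronskians of Guruswami and Kopparty \cite{GK}; see also \cite{FS,FG}, and see \cite{GXY,GRSZ,CDG} for designs over small fields.

\subsection{Koszul flattenings}

Fix an integer $m\geq1$, and let $V$ be a $\K$-vector space with basis $e_0,\ldots,e_{2m-2}$. The \textbf{Koszul flattening} (see \cite{LO}) of a tuple $X=(X_0,\ldots,X_{2m-2})$ of $n\times n$ matrices is the linear map
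\[
\Kos(X)\colon \Lambda^{m-1}V\otimes\K^n\longrightarrow\Lambda^{m}V\otimes\K^n,\qquad
\omega\otimes y\longmapsto\sum_{i=0}^{2m-2}(e_i\wedge\omega)\otimes X_iy .
\]
Put
\[ b_m=\binom{2m-2}{m-1}. \]
For a non-zero $v\in V$, the map $\omega\mapsto v\wedge\omega$ on $\Lambda^{m-1}V$ has rank $b_m$. Moreover,
\begin{equation}\label{eq:dim}
\dim\Lambda^{m-1}V=\dim\Lambda^mV=\Big(2-\frac1m\Big)b_m .
\end{equation}

Let $H=(H_0,\ldots,H_{2m-2})$ be the standard basis of the $m\times m$ Hankel matrices. Thus, with rows and columns indexed from $0$ to $m-1$, the entry $(a,b)$ of $H_i$ is $1$ if $a+b=i$ and $0$ otherwise. The next result is known. We include a short proof which works in every characteristic.

\begin{proposition}(see \cite{LO,Landsberg,DM1})\label{prop:hankel}
The map $\Kos(H)$ is bijective, and so it has rank $(2m-1)b_m$.
\end{proposition}
\begin{proof}
By \eqref{eq:dim} it suffices to prove injectivity. An element of the kernel is a list $\omega_0,\ldots,\omega_{m-1}\in\Lambda^{m-1}V$ such that
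\begin{equation}\label{eq:kernel}
\sum_{b=0}^{m-1}e_{a+b}\wedge\omega_b=0\qquad\text{for }0\leq a\leq m-1 .
\end{equation}
Consider the linear map $\omega\mapsto\widetilde\omega$ from $\Lambda^jV$ to $\K[z_1,\ldots,z_j]$ which sends $e_{i_1}\wedge\cdots\wedge e_{i_j}$ to $\det(z_u^{i_v})_{u,v\in[j]}$. It is injective, since distinct basis vectors are sent to non-zero polynomials with no monomial in common.

For $\omega\in\Lambda^{m-1}V$, Laplace expansion shows that the image of $e_i\wedge\omega$ is
\[ \sum_{u=1}^m(-1)^{u-1}z_u^i\,\widetilde\omega(z_1,\ldots,\widehat{z_u},\ldots,z_m). \]
Hence \eqref{eq:kernel} becomes $\sum_{u=1}^m z_u^aG_u=0$ for $0\leq a\leq m-1$, where
\[ G_u=(-1)^{u-1}\sum_{b=0}^{m-1}z_u^b\,\widetilde{\omega_b}(z_1,\ldots,\widehat{z_u},\ldots,z_m). \]
The Vandermonde determinant $\det(z_u^a)$ is a non-zero polynomial, so $G_1=0$. The coefficient of $z_1^b$ in $G_1$ is $\widetilde{\omega_b}(z_2,\ldots,z_m)$, and therefore every $\omega_b$ is zero.
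\end{proof}

\subsection{Projective varieties}

Grassmannians are projective varieties. So, for any variety $Z$, the projection $Z\times\Gr(r,\K^k)\to Z$ sends closed sets to closed sets. We also need Borel's fixed point theorem.

\begin{theorem}(see \cite[Theorem 10.4]{Borel})\label{th:borel}
If a connected solvable linear algebraic group over $\K$ acts on a non-empty projective variety, then it has a fixed point.
\end{theorem}

The variety is not required to be irreducible, since a connected group preserves each irreducible component.

\section{First properties of the Koszul weight}\label{sec:first}

We attach a number to every space of matrices, and we minimize it over the restrictions of a tensor.

\begin{definition}
The $m$-th \textbf{Koszul weight} of a subspace $L\subseteq\K^{n\times n}$ is
\[ \kappa_m(L)=\frac1{b_m}\max\left\{\rk(\Kos(X))\colon X\in L^{2m-1}\right\}. \]
For a $k\times n\times n$ tensor $T$ over $\K$ and for $r\in[k]$, we put
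\[ \kappa_{m,r}(T)=\min\left\{\kappa_m(T(S))\colon S\in\Gr(r,\K^k)\right\}. \]
\end{definition}

These numbers do not change if all the matrices are multiplied on the left and on the right by fixed invertible matrices, or if zero rows and columns are appended.

\begin{proposition}\label{prop:basic}
The following hold.
\begin{enumerate}
\item If $L$ is contained in the span of $R$ matrices of rank at most one, then $\kappa_m(L)\leq R$.
\item For every real number $b\geq0$, the pairs $(T,S)$ such that $\kappa_m(T(S))\leq b$ form a closed subset of $\mathrm{Hom}(\K^k,\K^{n\times n})\times\Gr(r,\K^k)$.
\item Let $M_1,\ldots,M_t$ be linear maps from $\K^k$ to spaces of square matrices, and let $T(x)=\diag(M_1(x),\ldots,M_t(x))$. Then, for every subspace $S$ of $\K^k$,
\[ \kappa_m(T(S))=\sum_{i=1}^t\kappa_m(M_i(S)). \]
\end{enumerate}
\end{proposition}
\begin{proof}
1. Write $X_i=\sum_{j=1}^Rc_{i,j}Y_j$ with $\rk(Y_j)\leq1$, and put $v_j=\sum_ic_{i,j}e_i$. Then $\Kos(X)$ is the sum of the $R$ maps $\omega\otimes y\mapsto(v_j\wedge\omega)\otimes Y_jy$, each of which has rank at most $b_m$.

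2. On a standard affine chart of the Grassmannian, $S$ has a basis $x_1,\ldots,x_r$ which depends regularly on $S$. Put $X_i=\sum_j\lambda_{i,j}T(x_j)$, where the $\lambda_{i,j}$'s are indeterminates. The condition says that all the minors of $\Kos(X)$ of order $\lfloor b\,b_m\rfloor+1$ are zero as polynomials in the $\lambda_{i,j}$'s. The coefficients of these polynomials are regular functions of $(T,S)$.

3. For $(x_0,\ldots,x_{2m-2})\in S^{2m-1}$, the flattening of $(T(x_j))_j$ is the direct sum over $i$ of the flattenings of $(M_i(x_j))_j$. The $i$-th summand attains its maximal rank $b_m\kappa_m(M_i(S))$ on a non-empty open subset of $S^{2m-1}$. Since $S^{2m-1}$ is irreducible, these $t$ open sets have a common point.
\end{proof}

Item 3 does not require the blocks $M_i(x)$ to vary independently of one another. We will use it when $\dim S$ is far smaller than the total number of entries in the blocks.

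The next statement is the combination of border substitution and Koszul flattenings used in \cite{LMmat,LMhay}, in the form that we need.

\begin{theorem}\label{th:substitution}
Let $T$ be a $k\times n\times n$ tensor over $\K$. If $\kappa_{m,r}(T)>0$, then
\[ \br(T)\geq k-r+\kappa_{m,r}(T). \]
\end{theorem}
\begin{proof}
For an integer $b\geq0$, let $Z_b$ be the set of the tensors $T'$ with $\kappa_{m,r}(T')\leq b$. It is the projection of the closed set in 2. of Proposition \ref{prop:basic}, so it is closed.

We claim that $Z_b$ contains every tensor of rank at most $k-r+b$. Let $T'(x)=\sum_{j=1}^{k-r+b}\ell_j(x)Y_j$ with $\rk(Y_j)\leq 1$. The common kernel of $\ell_1,\ldots,\ell_{k-r}$ contains an $r$-dimensional subspace $S$, and $T'(S)$ lies in the span of the last $b$ matrices $Y_j$. So $T'\in Z_b$ by 1. of Proposition \ref{prop:basic}.

Therefore $Z_b$ contains every tensor of border rank at most $k-r+b$. Taking $b=\max\{0,\br(T)-k+r\}$, we get $0<\kappa_{m,r}(T)\leq b$. Hence $b=\br(T)-k+r$, and the assertion follows.
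\end{proof}

\begin{remark}\label{rk:limit}
By \eqref{eq:dim}, the Koszul weight of a space of $n\times n$ matrices is smaller than $2n$. So, for $k=n$, the bound of Theorem \ref{th:substitution} is always smaller than $3n$, and the coefficient $3$ in Theorem \ref{th:main} is the largest one that this method can give.
\end{remark}

\section{A bound for the tensor of a subspace design}\label{sec:bound}

\subsection{Spaces of matrices of small codimension}

A subspace design does not make the projection onto a block surjective. In our application a typical block will miss about one row's worth of dimensions, in an unknown position. The following theorem shows that this costs only a constant in the Koszul weight. The use of Borel-fixed subspaces in border rank arguments goes back to \cite{LMmat}.

\begin{theorem}\label{th:robust}
If $L$ is a subspace of $\K^{2m\times2m}$ of codimension $c$, then
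\[ \kappa_m(L)\geq 4m-2-\frac{4c}{m}. \]
\end{theorem}
\begin{proof}
\textbf{Step 1:} We replace $L$ by a space spanned by matrices $E_{a,b}$.\\
Let $Z$ be the set of the subspaces $L'$ of $\K^{2m\times2m}$ of codimension $c$ with $\kappa_m(L')\leq\kappa_m(L)$. It contains $L$. It is closed in the Grassmannian, by 2. of Proposition \ref{prop:basic} applied to the identity map of $\K^{2m\times 2m}$. Let $B$ be the group of the invertible lower triangular matrices of order $2m$. The connected solvable group $B\times B$ acts by $X\mapsto gXh^\top$ and preserves $Z$. By Theorem \ref{th:borel} it fixes some $L_0\in Z$, and it is enough to prove the bound for $L_0$.

The pairs of diagonal matrices act on the $E_{a,b}$'s through distinct characters. So $L_0$ is spanned by the $E_{a,b}$'s which it contains. If $a'>a$, then $(I+E_{a',a})E_{a,b}=E_{a,b}+E_{a',b}$, and a similar identity holds for the columns. It follows that
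\begin{equation}\label{eq:stair}
E_{a,b}\in L_0,\quad a'\geq a,\quad b'\geq b\qquad\Longrightarrow\qquad E_{a',b'}\in L_0 .
\end{equation}
Exactly $c$ of the matrices $E_{a,b}$ do not belong to $L_0$.

\noindent\textbf{Step 2:} We place two Hankel blocks in $L_0$, up to a few rows and columns.\\
Let
\[ \alpha=|\{a\in[m]\colon E_{a,m+1}\notin L_0\}|,\qquad \beta=|\{b\in[m]\colon E_{m+1,b}\notin L_0\}|. \]
By \eqref{eq:stair}, $E_{a,b}\notin L_0$ whenever $a\leq\alpha$ and $b\leq m$, so $\alpha m\leq c$. In the same way, $\beta m\leq c$. Again by \eqref{eq:stair}, $L_0$ contains $E_{a,b}$ if $a>\alpha$, $a\leq m$ and $b>m$, and also if $b>\beta$, $b\leq m$ and $a>m$.

Let $P$ and $Q$ be obtained from the identity matrix of order $m$ by replacing with zero the first $\alpha$ and the first $\beta$ diagonal entries, respectively. Then
\[ X_i=\begin{pmatrix}0&PH_i\\ H_iQ&0\end{pmatrix}\in L_0\qquad\text{for }0\leq i\leq 2m-2 . \]
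Up to reordering the bases, $\Kos(X)$ is the direct sum of $(I\otimes P)\Kos(H)$ and $\Kos(H)(I\otimes Q)$. By Proposition \ref{prop:hankel} and \eqref{eq:dim}, these two maps have rank $(m-\alpha)(2-1/m)b_m$ and $(m-\beta)(2-1/m)b_m$. Hence
\[ \kappa_m(L_0)\geq(2m-\alpha-\beta)\Big(2-\frac1m\Big)\geq4m-2-2(\alpha+\beta)\geq 4m-2-\frac{4c}m .\qedhere \]
\end{proof}

\subsection{Sum-rank metric codes and their tensors}

\begin{construction}\label{con:tensor}
Let $\U=(U_1,\ldots,U_t)$ be a list of subspaces of $\K^k$, all of dimension $4m^2$. For each $i\in[t]$, choose a basis $\{u_{i,a,b}\colon a,b\in[2m]\}$ of $U_i$. Define
\[ M_i(x)=(x\cdot u_{i,a,b})_{a,b\in[2m]},\qquad T_\U(x)=\diag(M_1(x),\ldots,M_t(x)). \]
Then $T_\U$ is a $k\times2mt\times2mt$ tensor.
\end{construction}

The image of $T_\U$ is a sum-rank metric code with $t$ blocks of size $2m\times2m$. As in \cite{NSZ,SZ}, what a subcode loses on a block is measured by an intersection.

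\begin{proposition}\label{prop:dictionary}
For every subspace $S$ of $\K^k$, the codimension of $M_i(S)$ in $\K^{2m\times2m}$ is $\dim(U_i\cap S^\perp)$.
\end{proposition}
\begin{proof}
The linear form $X\mapsto\sum_{a,b}c_{a,b}X_{a,b}$ vanishes on $M_i(S)$ if and only if $\sum_{a,b}c_{a,b}u_{i,a,b}\in S^\perp$. Since the $u_{i,a,b}$'s form a basis of $U_i$, the annihilator of $M_i(S)$ is isomorphic to $U_i\cap S^\perp$.
\end{proof}

We can now pass from the design property to the border rank.

\begin{theorem}\label{th:design}
Let $r\in[k]$, and let $\U=(U_1,\ldots,U_t)$ be a strong $(k-r,A)$-subspace design in $\K^k$ whose elements have dimension $4m^2$. Then
\[ \kappa_{m,r}(T_\U)\geq t(4m-2)-\frac{4A}m . \]
If the right hand side is positive, then
\[ \br(T_\U)\geq k-r+t(4m-2)-\frac{4A}m . \]
\end{theorem}
\begin{proof}
Let $S\in\Gr(r,\K^k)$, so that $\dim S^\perp=k-r$. By 3. of Proposition \ref{prop:basic}, Theorem \ref{th:robust} and Proposition \ref{prop:dictionary},
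\[ \kappa_m(T_\U(S))=\sum_{i=1}^t\kappa_m(M_i(S))\geq t(4m-2)-\frac4m\sum_{i=1}^t\dim(U_i\cap S^\perp)\geq t(4m-2)-\frac{4A}m . \]
The second part follows from Theorem \ref{th:substitution}.
\end{proof}

\section{Constructions}\label{sec:constr}

\subsection{Large fields}

\begin{construction}\label{con:folded}
Put $w=4m^2$ and $r=2w$, and let $k\geq r$ and $t\geq1$. Let $\gamma\in\K^*$ have multiplicative order at least $\max\{k,tr\}$, possibly infinite. For $z\in\K$, put $\nu(z)=(1,z,\ldots,z^{k-1})$. Define
\[ u_{i,a,b}=\nu\big(\gamma^{(i-1)r+2m(a-1)+b-1}\big),\qquad i\in[t],\quad a,b\in[2m]. \]
Let $U_i$ be the span of the $u_{i,a,b}$'s, and let $\U(\gamma)=(U_1,\ldots,U_t)$.
\end{construction}

Thus $U_i$ is spanned by the vectors $\nu(\gamma^{(i-1)r+j})$ with $0\leq j<w$. They are linearly independent,uniquely because $w\leq k$ and the evaluation points are distinct. If we identify $\K^k$ with the space of the polynomials of degree less than $k$, then $f\cdot\nu(z)=f(z)$. So each block of $T_{\U(\gamma)}(f)$ lists the values of $f$ on $w$ consecutive powers of $\gamma$.

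The proof of the next result is the folded Wronskian argument of \cite{GK}, applied to a space of polynomials whose dimension exceeds the number of points in a block.

\begin{proposition}\label{prop:wronskian}
The list $\U(\gamma)$ is a strong $(k-r,2k)$-subspace design in $\K^k$.
\end{proposition}
\begin{proof}
Let $W\in\Gr(k-r,\K^k)$, and put $S=W^\perp$ and $c_i=\dim(U_i\cap W)$. Choose a basis $f_1,\ldots,f_r$ of $S$ made of monic polynomials of distinct degrees $d_1,\ldots,d_r$. Consider
\[ F(z)=\big(f_l(\gamma^jz)\big)_{0\leq j<r,\ l\in[r]},\qquad \Delta(z)=\det F(z). \]
The coefficient of $z^{d_1+\cdots+d_r}$ in $\Delta$ is the Vandermonde determinant $\det(\gamma^{jd_l})$. It is non-zero, since the $\gamma^{d_l}$'s are distinct. So $\Delta$ is a non-zero polynomial of degree less than $rk$.

Let $i\in[t]$ and $0\leq h\leq w$, and put $z_{i,h}=\gamma^{(i-1)r-h}$. The rows $h,\ldots,h+w-1$ of $F(z_{i,h})$ form the matrix
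\[ \big(f_l(\gamma^{(i-1)r+j})\big)_{0\leq j<w,\ l\in[r]} . \]
Its left kernel is isomorphic to $U_i\cap S^\perp$, and so it has dimension $c_i$. Hence, after an invertible row operation with constant coefficients, $c_i$ rows of $F(z)$ are divisible by $z-z_{i,h}$. Thus $z_{i,h}$ is a root of $\Delta$ of multiplicity at least $c_i$.

The exponents $(i-1)r-h$ are distinct, and any two of them differ by less than $tr$. So the $t(w+1)$ points $z_{i,h}$ are distinct. Therefore
\[ (w+1)\sum_{i=1}^tc_i<rk=2wk, \]
which gives $\sum_ic_i<2k$.
\end{proof}

We state the resulting bound also for tensors which are not cubic.

\begin{theorem}\label{th:large}
Let $k\geq512$ and $6k^{2/3}\leq n\leq k$. Put $m=\lfloor k^{1/3}\rfloor$ and $t=\lfloor n/(2m)\rfloor$, and let $\gamma\in\K^*$ have order at least $\max\{k,4mn\}$. Let $T$ be the $k\times n\times n$ tensor obtained from $T_{\U(\gamma)}$ by appending zero rows and columns. Then
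\[ \br(T)\geq k+2n-19k^{2/3}. \]
\end{theorem}
\begin{proof}
We have $m\geq8$, $t\geq1$, $r=8m^2\leq8k^{2/3}\leq k$ and $tr\leq4mn$. So Construction \ref{con:folded} applies. Since $t\geq n/(2m)-1$, Theorem \ref{th:design} and Proposition \ref{prop:wronskian} give
\[ \kappa_{m,r}(T)\geq t(4m-2)-\frac{8k}m\geq2n-4m-\frac{n+8k}m\geq 2n-4m-\frac{9k}m . \]
Now $4m\leq\frac12k^{2/3}$. Also $k^{1/3}<m+1\leq\frac98m$, so that $9k/m\leq\frac{81}8k^{2/3}$. Hence
\[ \kappa_{m,r}(T)\geq2n-11k^{2/3}>0. \]
The assertion follows from Theorem \ref{th:substitution} and $r\leq8k^{2/3}$.
\end{proof}

\begin{corollary}\label{cor:zero}
Item 1 of Theorem \ref{th:main} holds.
\end{corollary}
\begin{proof}
If $n\geq512$, apply Theorem \ref{th:large} with $k=n$ and $\gamma=2$, which has infinite order in characteristic zero. The non-zero entries of the tensor are the integers
\[ 2^{\,d\,(8m^2(i-1)+2m(a-1)+b-1)},\qquad 0\leq d<n,\quad i\in[t],\quad a,b\in[2m]. \]
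Each of them has $O(n^{7/3})$ binary digits, so the tensor is explicit.

If $n<512$, then $3n-19n^{2/3}<n$. In this case we take the tensor $x\mapsto\diag(x_1,\ldots,x_n)$, which has border rank $n$ because it is injective.
\end{proof}

\subsection{Prime fields}

Over $\F_p$ we take $\gamma$ in an extension field and we expand each entry of a block as a matrix over $\F_p$. The coefficients of $f$ are not expanded. Over $\K$, the resulting tensor is defined by a union of Galois conjugate designs.

\begin{theorem}\label{th:prime}
There are absolute constants $C_0$ and $n_0$ with the following property. For every fixed prime $p$ and every $n\geq n_0$, there are an explicit $n\times n\times n$ tensor $T$ over $\F_p$ and integers $m\geq 1$ and $r\leq C_0(n\log n)^{2/3}$ such that
\[ \kappa_{m,r}(T)\geq2n-C_0(n\log n)^{2/3}>0 \]
over every algebraically closed field $\K$ of characteristic $p$.
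\end{theorem}
\begin{proof}
Let $e$ be the least integer such that $q=p^e>n^2$, so that $e\leq2\log_2n+1$. Let $\gamma$ be a generator of $\F_q^*$, and put
\[ k=n,\qquad m=\lfloor(ne)^{1/3}\rfloor,\qquad r=8m^2,\qquad t=\left\lfloor\frac n{2me}\right\rfloor . \]
If $n_0$ is large enough, then $r\leq n$, $t\geq1$ and $tr\leq4mn\leq n^2\leq q-1$. Hence Construction \ref{con:folded} applies to $\gamma$, and also to each of its conjugates $\gamma^{p^j}$, since they have the same order.

Fix an $\F_p$-basis $\xi_1,\ldots,\xi_e$ of $\F_q$. For $z\in\F_q$, define $\rho(z)\in\F_p^{e\times e}$ by $z\xi_b=\sum_a\rho(z)_{a,b}\,\xi_a$. For $x\in\F_p^n$, let $T(x)$ be obtained from $T_{\U(\gamma)}(x)$ by replacing each entry $z$ with $\rho(z)$, and then appending $n-2mte$ zero rows and columns. This is a tensor over $\F_p$. Since $q\leq pn^2$, a model of $\F_q$ and the element $\gamma$ can be found by exhaustive search in polynomial time. So $T$ is explicit.

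Embed $\F_q$ in $\K$. The Moore matrix $P=(\xi_a^{p^j})_{0\leq j<e,\ a\in[e]}$ is invertible. Raising the equations which define $\rho(z)$ to the powers $p^j$, we get
\[ P\rho(z)P^{-1}=\diag\big(z,z^p,\ldots,z^{p^{e-1}}\big). \]
Now discard the appended rows and columns, conjugate by $\diag(P,\ldots,P)$, and group the rows and the columns according to $j$. For every standard basis vector $x$, this turns $T(x)$ into
\[ \diag\Big(T_{\U(\gamma)}(x),\,T_{\U(\gamma^p)}(x),\,\ldots,\,T_{\U(\gamma^{p^{e-1}})}(x)\Big). \]
The transformation does not depend on $x$, so by linearity the same is true for every $x\in\K^n$. Therefore $\kappa_{m,r}(T)=\kappa_{m,r}(T_{\U'})$, where $\U'$ is the concatenation of the $e$ lists $\U(\gamma^{p^j})$.

By Proposition \ref{prop:wronskian}, $\U'$ is a strong $(n-r,2ne)$-subspace design, and it has $et\geq n/(2m)-e$ elements. Theorem \ref{th:design} gives
\[ \kappa_{m,r}(T)\geq et(4m-2)-\frac{8ne}m\geq2n-\frac nm-4me-\frac{8ne}m . \]
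Each of $r$, $n/m$, $me$ and $ne/m$ is $O((n\log n)^{2/3})$, with a constant which does not depend on $p$. This proves the assertion, after enlarging $n_0$ if necessary.
\end{proof}

\begin{corollary}\label{cor:prime}
Item 2 of Theorem \ref{th:main} holds.
\end{corollary}
\begin{proof}
For $n\geq n_0$, Theorems \ref{th:prime} and \ref{th:substitution} give $\br(T)\geq3n-2C_0(n\log n)^{2/3}$. We take $C\geq2C_0$ so large that the claimed bound is negative for $2\leq n<n_0$.
\end{proof}

\subsection{Tensors with entries zero and one}

Finally, we show that a lower bound on $\kappa_{m,r}$ lifts from positive characteristic to characteristic zero.

\begin{proposition}\label{prop:lift}
Let $T$ be a $k\times n\times n$ tensor with integer entries, and let $\overline T$ be its reduction modulo a prime $p$. Suppose that $\kappa_{m,r}(\overline T)\geq b$ over every algebraically closed field of characteristic $p$. Then $\kappa_{m,r}(T)\geq b$ over every algebraically closed field $\K$ of characteristic zero.
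\end{proposition}
\begin{proof}
There is a valuation ring $\mathcal O$ of $\K$ whose maximal ideal contains $p$; see \cite[Theorem 10.2]{Matsumura}. Its residue field $\K'$ has characteristic $p$. It is algebraically closed, because a monic polynomial over $\mathcal O$ has all its roots in $\mathcal O$.

Let $S\in\Gr(r,\K^k)$ be the row space of an $r\times k$ matrix. Choose an $r\times r$ submatrix whose determinant has least valuation, and multiply on the left by its inverse. By Cramer's rule, the new matrix has entries in $\mathcal O$, and it contains an identity submatrix. So the reductions of its rows span a subspace $S'$ of $(\K')^k$ of dimension $r$.

By hypothesis, there are $x'_0,\ldots,x'_{2m-2}\in S'$ such that the flattening of $(\overline T(x'_i))_i$ has rank at least $b\,b_m$. Lift each $x'_i$ to a vector $x_i\in S\cap\mathcal O^k$. The flattening of $(T(x_i))_i$ has entries in $\mathcal O$ and reduces to the previous one. A minor with non-zero reduction is non-zero, and so $\kappa_m(T(S))\geq b$.
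\end{proof}

\begin{corollary}\label{cor:binary}
Item 3 of Theorem \ref{th:main} holds.
\end{corollary}
\begin{proof}
As in Corollary \ref{cor:prime}, we may assume that $n\geq n_0$. Take the tensor of Theorem \ref{th:prime} for $p=2$, and read its entries as the integers $0$ and $1$. By Proposition \ref{prop:lift}, the bound on $\kappa_{m,r}$ holds in characteristic zero as well as in characteristic two. The assertion follows from Theorem \ref{th:substitution}.
\end{proof}

Corollaries \ref{cor:zero}, \ref{cor:prime} and \ref{cor:binary} complete the proof of Theorem \ref{th:main}.

\section{Conclusions and open problems}\label{sec:concl}

We showed that a strong subspace design over an algebraically closed field defines a tensor of large border rank. With folded Wronskian designs, this gives explicit tensors of border rank $3n-o(n)$ or more over every field, and it solves Problems \ref{prob:A} and \ref{prob:B}.
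The following questions are not answered here.

\begin{itemize}
\item Are there explicit $n\times n\times n$ complex tensors of rank, or of border rank, at least $(3+\varepsilon)n$ for some fixed $\varepsilon>0$? By Remark \ref{rk:limit}, Theorem \ref{th:substitution} cannot prove such a bound. See \cite{EGOW} for more general barriers.
\item Can the exponent $2/3$ in Theorem \ref{th:main} be lowered? It arises from balancing the loss $r=8m^2$ in the substitution against the loss $O(n/m)$ in the flattening.
\item Can the logarithmic factor be removed over $\F_2$? It comes only from the number of conjugate designs in Theorem \ref{th:prime}.
\item Construct a single explicit tensor with entries in $\{0,1\}$ whose border rank is at least $3n-o(n)$ in all characteristics at once.
\item Prove a similar bound for explicit symmetric tensors.
\end{itemize}

\end{document}
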